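\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notations}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

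\title{The cyclicity problem in division fields of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analogue of Serre's cyclicity theorem in higher dimension, under the Generalized Riemann Hypothesis. For every abelian surface $A/\QQ$, we prove that $A(\FF_p)$ is generated by two elements for a positive proportion of primes, unless a finite set of division fields forbids it. The density is the predicted Artin-like constant if $A$ has extra endomorphisms, and the lower density is at least $81\%$ of that constant otherwise. Using also the Poisson--Dirichlet law for $p-1$, we show that for a surface with maximal Galois image, at least $12\%$ of the groups $A(\FF_p)$ have a cyclic subgroup whose index is $1$ or a prime below $p^{3/10+\epsilon}$. In any dimension $g$, we show that a positive proportion of the reductions have a subgroup of bounded index generated by $g$ elements. Large primes are handled by a height bound for the equations of Humbert surfaces.
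\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $E$ be an elliptic curve over $\QQ$. In 1967, Hooley \cite{Hooley} deduced Artin's primitive root conjecture from the \emph{Generalized Riemann Hypothesis} (GRH) for Dedekind zeta functions. Ten years later, Serre \cite{Serre78} adapted the method and proved, under GRH, that the primes $p$ for which $E(\FF_p)$ is cyclic have density
\begin{equation}\label{serre-constant}
\sum_{n=1}^{\infty}\frac{\mu(n)}{[\QQ(E[n]):\QQ]}.
\end{equation}
An Artin-like problem of this kind has two parts: one must evaluate the constant, and one must prove that it counts primes. For the first part, Lenstra, Moree, and Stevenhagen \cite{LMS} treated such constants as Haar measures in a profinite Galois group. Akbary and Fakhari \cite{AF} extended their method to general multiplicative weights, for Kummer fields and for the division fields of Serre curves. Our subject is the second part, for abelian varieties of dimension greater than one.

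Let $A/\QQ$ be an abelian variety of dimension $g$. For a prime $p$ of good reduction, let $r(p)\leq 2g$ be the least number of generators of $A(\FF_p)$. Let $G$ be the Galois group over $\QQ$ of the field generated by all torsion points of $A$, and let $\nu$ be its normalized Haar measure. For $\sigma\in G$ and a prime $\ell$, let $d_\ell(\sigma)$ be the dimension of the subspace of $A[\ell]$ fixed by $\sigma$. The predicted density of the primes with $r(p)\leq r$ is
\begin{equation}\label{constant}
c_A(r)=\nu\left(\{\sigma\in G;\ d_\ell(\sigma)\leq r\text{ for all primes }\ell\}\right).
\end{equation}
For $g=r=1$ this is \eqref{serre-constant}. The smallest value of $r$ for which one can hope to treat \emph{all} abelian varieties of dimension $g$ is $r=g$, as the example $A=E^g$ shows.

Serre's argument extends to the case $r=2g-1$, in which the primes to be discarded split completely in a division field; see Akbary and Ghioca \cite{AG} and Virdol \cite{Virdol}. For smaller $r$, one must discard large conjugacy classes. The error term in the Chebotarev density theorem then exceeds the main term long before $\ell$ reaches the end of its range, even under GRH. For heuristics on surfaces, see \cite{CFHS} and \cite{HLMW}. We call an abelian surface \emph{typical} if $\End(A_{\Qbar})=\ZZ$. We know of no earlier result, with or without GRH, that gives infinitely many primes with $r(p)\leq2$ for a typical surface.

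Our first theorem treats $r=g=2$ with no restriction on the surface.

\begin{theorem}\label{main1}
Assume GRH. Let $A/\QQ$ be an abelian surface, and set
$$N_A(x)=\#\{p\leq x;\ A(\FF_p)\text{ is generated by two elements}\}.$$

(i) If $A$ is not typical, then $N_A(x)=(c_A(2)+o(1))\li(x)$.

(ii) If $A$ is typical, then
$$\left(1-\log\tfrac65\right)c_A(2)\leq\liminf_{x\to\infty}\frac{N_A(x)}{\li(x)}\leq\limsup_{x\to\infty}\frac{N_A(x)}{\li(x)}\leq c_A(2),$$
where $1-\log\frac65=0.817\cdots$.

(iii) In both cases, $c_A(2)>0$ if and only if some $\sigma\in G$ has $d_\ell(\sigma)\leq2$ for all $\ell$. If there is no such $\sigma$, then $N_A(x)$ is bounded.
\end{theorem}

Our other results use the following recent theorem \cite{PD}, which was conjectured by Ford, Konyagin, and Luca. Let $P_1(n)\geq P_2(n)\geq\cdots$ be the prime factors of $n$ with multiplicity, followed by $1$'s.

\begin{theorem}[OpenAI]\label{PD}
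Let $p$ be chosen uniformly among the primes in $[3,x]$. As $x\to\infty$, the finite joint distributions of the sequence $(\log P_j(p-1)/\log(p-1))_{j\geq1}$ converge to those of the Poisson--Dirichlet law with parameter one.
\end{theorem}

For a typical surface with no local obstruction, one expects $A(\FF_p)$ to be cyclic for a positive proportion of primes. We come within one prime of this. Let $i(p)$ be the least index of a cyclic subgroup of $A(\FF_p)$. We say that $A$ has \emph{maximal image} if it is principally polarized and $\Gal(\QQ(A[\ell])/\QQ)=\GSp_4(\FF_\ell)$ for every $\ell$. Such surfaces are typical, and they play the role of Serre curves. They include the Jacobians of almost all curves $y^2=f(x)$ with $\deg f=6$ (see \cite{LSTX}).

\begin{theorem}\label{main2}
Assume GRH. Let $A/\QQ$ be a typical abelian surface, and let $\epsilon>0$. For $N\geq1$, let $\mathcal P_N$ be the set of primes $p$ such that $i(p)=n\ell$, where $n\leq N$ and $\ell$ is either $1$ or a prime not exceeding $p^{3/10+\epsilon}$.

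(i) For some $N$, the set $\mathcal P_N$ has lower density at least $0.26$.

(ii) The set $\mathcal P_1$ has lower density at least $0.26-\frac23(1-c_A(1))$.

(iii) If $A$ has maximal image, then $\mathcal P_1$ has lower density at least $0.12$.
\end{theorem}

Since $\#A(\FF_p)\sim p^2$, part (i) gives the following partial analogue of Duke's theorem \cite{Duke} on the exponent of $E(\FF_p)$.

\begin{corollary}
Assume GRH. For every typical abelian surface $A/\QQ$ and every $\epsilon>0$, the primes $p$ for which $A(\FF_p)$ has a point of order greater than $p^{17/10-\epsilon}$ have lower density at least $0.26$.
\end{corollary}

In arbitrary dimension, we reach $g$ generators up to a bounded index.

\begin{theorem}\label{main3}
Assume GRH. Let $A/\QQ$ be an abelian variety of dimension $g$. There is an integer $N$ such that, for a set of primes of positive lower density, $A(\FF_p)$ has a subgroup of index at most $N$ that is generated by $g$ elements.
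\end{theorem}

\begin{remarks}
(i) If $A(\mathbb R)$ is connected, then complex conjugation has $d_\ell=g$ for all $\ell$. Hence, under GRH, every abelian surface with connected real locus has $r(p)\leq2$ for a positive proportion of primes.

(ii) The number $g$ in Theorem \ref{main3} cannot be lowered. A subgroup of $E(\FF_p)^g$ generated by $g-1$ elements has index at least the exponent of $E(\FF_p)$, and this exponent is at least $\sqrt p-1$.

(iii) Throughout, GRH is the Riemann hypothesis for Dedekind zeta functions. We use neither Artin's holomorphy conjecture nor a pair correlation hypothesis. Proofs of GRH have just been announced (see \cite[Theorem 1.1]{Liu} and the work cited there). We do not rely on them, and we keep the hypothesis in our statements. Theorem \ref{PD} is quoted from a preprint, and it is not used in Theorem \ref{main1}.

(iv) Our results fall short of the full conjectures in two ways. For typical surfaces, we do not prove that the density in Theorem \ref{main1} exists. We also do not prove that $A(\FF_p)$ is cyclic infinitely often. The primes $\ell$ that we cannot control lie, up to $\epsilon$ in the exponents, in $[p^{1/4},p^{3/10}]$ in the first case and in $[p^{1/6},p^{3/10}]$ in the second.
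\end{remarks}

We now describe the proofs. As in \cite{Hooley}, the primes $\ell$ that may obstruct are divided into three ranges. For small $\ell$, we count the fixed points of Frobenius on $A[\ell]$, which is more efficient than applying the Chebotarev theorem to the obstructing classes. In the middle range, we use the condition $\ell\mid p-1$. In Theorems \ref{main2} and \ref{main3}, we select primes for which $p-1$ has no prime factor in a troublesome range, an idea used for primitive roots in \cite{PR}. For large $\ell$, Hooley's argument uses the size of $a^m-1$, and we need a substitute. We observe that an obstruction at a large prime $\ell$ forces the reduction of $A$ to have real multiplication by an order of small discriminant. We then apply the following unconditional estimate (see Section \ref{sec:humbert} for the terminology).

\begin{theorem}\label{humbert-count}
Let $A/\QQ$ be a typical abelian surface, and let $Y\geq2$. The number of primes of good ordinary reduction at which the reduction of $A$ has a symmetric endomorphism $\beta$ with $0<\disc\beta\leq Y$ is $O_A(Y^{5/2}\log Y)$.
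\end{theorem}

Estimates of this type for special divisors occur in the work of Charles \cite{Charles} and of Shankar, Shankar, Tang, and Tayou \cite{SSTT}, where they are part of a proof that exceptional primes exist. They are obtained there by Arakelov theory, and we do not claim the order of magnitude as new. We give a direct proof from Siegel's lemma, using the restriction of Siegel modular forms to modular curves, as in Poor and Yuen \cite{PY}. The exponent $3/10$ in our theorems comes from $5/2$. In Theorem \ref{main2}, it is essential that $3/10<2\cdot\frac16$.

Section \ref{sec:division} collects what we need about division fields, and Section \ref{sec:humbert} proves Theorem \ref{humbert-count}. Theorem \ref{main1} is proved in Section \ref{sec:proof1}, the first two parts of Theorem \ref{main2} in Section \ref{sec:proof2}, and Theorem \ref{main3} in Section \ref{sec:proof3}. Section \ref{sec:maximal} deals with surfaces of maximal image.

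\begin{notation}
The letters $\ell$ and $q$ denote primes, and $p$ denotes a prime of good reduction. We fix a polarization of $A$ over $\QQ$. Implied constants may depend on $A$, and a prime $\ell$ is \emph{large} if it exceeds a suitable bound depending on $A$. We write $G(\ell)=\Gal(\QQ(A[\ell])/\QQ)$. The Frobenius endomorphism of the reduction $A_p$ is $F=F_p$, and $V=pF^{-1}$ is its adjoint for the Weil pairing. For $\ell\neq p$, we identify $F_p$ with a Frobenius element of $G(\ell)$. We set $r_\ell(p)=\dim A(\FF_p)[\ell]$. Thus $r(p)=\max_\ell r_\ell(p)$, where $r_\ell(p)=d_\ell(F_p)$ for $\ell\neq p$, and $r_p(p)\leq g$.

For a surface, we set $\theta_p=F+V$. It is a root of $X^2-s_pX+t_p\in\ZZ[X]$, where $s_p=\tr F$, and both roots lie in $[-2\sqrt p,2\sqrt p]$. Hence
\begin{equation}\label{weil}
\#A(\FF_p)=(p+1)^2-s_p(p+1)+t_p,\qquad |s_p|\leq4\sqrt p,\qquad |t_p|\leq4p.
\end{equation}
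The surface $A_p$ is ordinary if and only if $p\nmid t_p$. Finally, $\rho$ denotes the Dickman function.
\end{notation}

\section{The division fields of an abelian variety}\label{sec:division}

In this section, $A/\QQ$ has arbitrary dimension $g$ unless stated otherwise. For large $\ell$, the Weil pairing on $A[\ell]$ is non-degenerate, and $G(\ell)$ acts by similitudes whose multiplier is the cyclotomic character. Let $S(\ell)$ be the kernel of the multiplier. It has index $\ell-1$ in $G(\ell)$. A subspace of dimension greater than $g$ is not isotropic, so
\begin{equation}\label{multiplier}
d_\ell(\sigma)>g\ \Longrightarrow\ \sigma\in S(\ell),\qquad\text{and}\qquad r_\ell(p)>g\ \Longrightarrow\ \ell\mid p-1.
\end{equation}
We use three theorems of Serre.

\begin{itemize}
\item[(S1)] There is an integer $c\geq1$ such that $G$ contains the homothety $t^c$ for every $t\in\widehat\ZZ^\times$ (see \cite[Th\'eor\`eme 3]{Win}).
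\item[(S2)] There is a number field $L$ such that the image of $\Gal(\Qbar/L)$ in $\prod_\ell\GL(T_\ell A)$ is the product of its projections $H_\ell$ (see \cite{Serre13}).
\item[(S3)] If $A$ is a typical surface, then $G(\ell)=\GSp_4(\FF_\ell)$ for all large $\ell$ (see \cite{Serre86}).
\end{itemize}

\begin{lemma}\label{u}
There is $\kappa>0$ such that, for every large $\ell$, some $u\in S(\ell)$ has $u^j-1$ invertible on $A[\ell]$ for all $1\leq j\leq\kappa\log\ell$.
\end{lemma}

\begin{proof}
We first find a prime $p_0$ such that $\alpha^2/p_0$ is not a root of unity for any eigenvalue $\alpha$ of $F_{p_0}$. Let $n$ be a common multiple of the orders of all roots of unity of degree at most $2g$. Fix a prime $\ell_0$, and let $\mathbf G$ be the Zariski closure of the image of $G$ in $\GL(V_{\ell_0}A)$, with multiplier $\mu$. By Sen's theorem \cite{Sen}, the Hodge--Tate cocharacter takes values in $\mathbf G$ over $\CC_{\ell_0}$. Its value at $t$ has eigenvalues $t$ and $1$, and multiplier $t$. Hence $\sigma\mapsto\det(\sigma^{2n}-\mu(\sigma)^n)$ is not identically zero on $\mathbf G$. Frobenius elements are Zariski dense in $\mathbf G$, so this function is non-zero at some $F_{p_0}$. This prime has the required property.

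By (S1), the element $u=p_0^{-c}F_{p_0}^{2c}$ lies in $G(\ell)$, and its multiplier is $1$. Up to a power of $p_0$, the determinant of $u^j-1$ is the reduction modulo $\ell$ of $\prod_\alpha(\alpha^{2cj}-p_0^{cj})$. This is a non-zero integer of absolute value at most $(2p_0^{cj})^{2g}$. It is smaller than $\ell$ if $j\leq\kappa\log\ell$ and $\kappa$ is small enough.
\end{proof}

Let $B(\ell)=\{\sigma\in G(\ell);\ d_\ell(\sigma)>g\}$, and set $b_\ell=\#B(\ell)/\#G(\ell)$.

\begin{lemma}\label{b}
We have $b_\ell\ll1/(\ell\log\ell)$. In particular, $\sum_{\ell>y}b_\ell\ll1/\log y$.
\end{lemma}

\begin{proof}
Let $\ell$ be large. If $\sigma$ and $\sigma u^j$ both lie in $B(\ell)$, then their fixed spaces share a non-zero vector, and this vector is fixed by $u^j$. By Lemma \ref{u} and \eqref{multiplier}, the sets $B(\ell)u^j$ with $0\leq j\leq\kappa\log\ell$ are therefore disjoint subsets of $S(\ell)$.
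\end{proof}

\begin{proposition}\label{positivity}
We have $c_A(g)>0$ if and only if some $\sigma\in G$ has $d_\ell(\sigma)\leq g$ for all $\ell$. If there is no such $\sigma$, then $r(p)>g$ for all but finitely many $p$.
\end{proposition}

\begin{proof}
Take $L$ and $H_\ell$ as in (S2), and set $n=[L:\QQ]$. By Lemma \ref{b}, we can choose $y$ with $n\sum_{\ell>y}b_\ell<1$. Let $U$ be the subgroup of $\prod_\ell H_\ell$ that acts trivially on $A[\ell]$ for all $\ell\leq y$. It is open in $G$, and for $\ell>y$ its image in $G(\ell)$ has index at most $n$.

Suppose that $d_\ell(\sigma)\leq g$ for all $\ell\leq y$. Then the same holds on the coset $\sigma U$. For $\ell>y$, the part of $\sigma U$ on which $d_\ell>g$ has measure at most $nb_\ell\,\nu(U)$. Hence $c_A(g)\geq\nu(U)(1-n\sum_{\ell>y}b_\ell)>0$. If there is no such $\sigma$, then $c_A(g)=0$, and every $p>y$ has $r_\ell(p)>g$ for some $\ell\leq y$.
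\end{proof}

The next lemma lists the sets of primes that we will discard.

\begin{lemma}\label{negligible}
(i) For each integer $s\neq0$, the primes with $\tr F_p=s$ have density zero.

(ii) Given $y$ and $\eta>0$, there is $N$ such that, outside a set of primes of upper density at most $\eta$, the part of $\#A(\FF_p)$ composed of primes $\ell\leq y$ is at most $N$.

(iii) If $A$ is a typical surface, then the primes with $|s_p|\leq8$, or $s_p^2=4t_p$, or $p\mid t_p$ have density zero.
\end{lemma}

\begin{proof}
(i) Let $\ell\nmid s$. By (S1), the homotheties in $G(\ell)$ form a subgroup of order at least $(\ell-1)/c$. Each of its cosets contains at most one element of trace $s$. Apply the Chebotarev theorem and let $\ell\to\infty$.

(ii) Fix $\ell$. For each $\sigma\in G$, only finitely many $t\in\ZZ_\ell^\times$ satisfy $\det(1-t^c\sigma\mid T_\ell A)=0$. By (S1) and Fubini's theorem, the closed set on which $\det(1-\sigma\mid T_\ell A)=0$ has measure zero. So the density of the primes with $\ell^k\mid\#A(\FF_p)$ tends to $0$ as $k\to\infty$.

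(iii) If $p\mid t_p$, then $t_p=jp$ with $|j|\leq4$. Thus each prime in question satisfies one of finitely many non-trivial polynomial relations in $(s_p,t_p,p)$. Each relation defines a proper closed subset of $\GSp_4$. By (S3), it holds for a proportion $O(1/\ell)$ of $G(\ell)$. Let $\ell\to\infty$.
\end{proof}

Let $\mathcal C_y(r)$ be the set of primes $p>y$ with $r_\ell(p)\leq r$ for all $\ell\leq y$. By the Chebotarev theorem, it has a density $\delta_y(r)$, and $\delta_y(r)$ decreases to $c_A(r)$ as $y\to\infty$. We use GRH only through the following lemma.

\begin{lemma}\label{grh}
Assume GRH, and let $\ell\leq x$. In (i) and (ii), we omit $p=\ell$.

(i) If $C\subset G(\ell)$ is stable under conjugation, then
$$\#\{p\leq x;\ F_p\in C\}=\frac{\#C}{\#G(\ell)}\li(x)+O(\#C\,\sqrt x\log x).$$

(ii) If $X$ is a finite $G(\ell)$-set and $X^\sigma$ is the set of points fixed by $\sigma$, then
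$$\sum_{p\leq x}\#X^{F_p}=\frac{\li(x)}{\#G(\ell)}\sum_{\sigma\in G(\ell)}\#X^\sigma+O(\#X\,\sqrt x\log x).$$

(iii) If $q\leq x$ is large in terms of $y$, then
$$\#\{p\leq x;\ p\in\mathcal C_y(r),\ q\mid p-1\}=\frac{\delta_y(r)}{q-1}\li(x)+O_y(\sqrt x\log x).$$
The same holds for the complement of $\mathcal C_y(r)$, with $1-\delta_y(r)$ in place of $\delta_y(r)$.
\end{lemma}

\begin{proof}
Let $M/K$ be a Galois extension of number fields with group $\Gamma$. Under GRH, the number of primes of $K$ of norm at most $x$ with Frobenius in a conjugation-stable set $C$ is
\begin{equation}\label{LO}
\frac{\#C}{\#\Gamma}\li(x)+O\left(\frac{\#C}{\#\Gamma}\sqrt x\,\bigl(\log|d_M|+[M:\QQ]\log x\bigr)\right)
\end{equation}
(see \cite{LO} and \cite[Th\'eor\`eme 4]{Serre81}). If $M/\QQ$ is Galois, then the logarithm of its root discriminant is at most $\log[M:\QQ]$ plus the sum of the logarithms of the ramified primes \cite[Proposition 6]{Serre81}. For $\QQ(A[\ell])$, and so for each of its subfields, the logarithm of the root discriminant is thus $O(\log\ell)$. This gives (i).

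For (ii), we may assume that $X=G(\ell)/H$ is transitive, so that the average of $\#X^\sigma$ is $1$. Let $K$ be the fixed field of $H$. Then $\#X^{F_p}$ is the number of degree one primes of $K$ above $p$. Apply \eqref{LO} with $M=K$. The primes of higher degree and the omitted primes contribute $O(\#X\sqrt x)$.

For (iii), let $M_y$ be the compositum of the fields $\QQ(A[\ell])$ with $\ell\leq y$. It is unramified at $q$, so it is linearly disjoint from $\QQ(\zeta_q)$. Apply \eqref{LO} to $M_y(\zeta_q)/\QQ$, with $\#C\leq[M_y:\QQ]$.
\end{proof}

\section{The equations of Humbert surfaces}\label{sec:humbert}

An endomorphism $\beta$ of a polarized abelian surface is \emph{symmetric} if it is fixed by the Rosati involution. Its eigenvalues on the Tate module are then real numbers $\beta_1,\beta_1,\beta_2,\beta_2$, and we set $\disc\beta=(\beta_1-\beta_2)^2$. For example, $\theta_p$ is symmetric and $\disc\theta_p=s_p^2-4t_p\leq16p$.

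Write a point of the Siegel upper half-space $\HH_2$ as $Z=\left(\begin{smallmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{smallmatrix}\right)$. For a positive integer $\Delta=4k+l$ with $l\in\{0,1\}$, set
$$\mathcal H_\Delta=\{Z\in\HH_2;\ \tau_3=k\tau_1+l\tau_2\}.$$
This is a connected complex manifold, whose image in the moduli space is the \emph{Humbert surface} of discriminant $\Delta$. We use the following classical facts.

\begin{itemize}
\item[(H1)] For the principally polarized surface with period matrix $Z$, the group of symmetric endomorphisms modulo $\ZZ$, with the quadratic form $\disc$, is isometric to the lattice of integer solutions of
$$a\tau_1+b\tau_2+c\tau_3+d(\tau_2^2-\tau_1\tau_3)+e=0,$$
with the form $b^2-4ac-4de$. If there is a primitive solution of discriminant $\Delta$, then $Z$ is $\Sp_4(\ZZ)$-equivalent to a point of $\mathcal H_\Delta$ (Humbert; see \cite[Section 4]{BW}).
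\item[(H2)] The ring of Siegel modular forms of degree two and even weight is the polynomial ring in four forms $\mathbf f=(f_4,f_6,f_{10},f_{12})$, which can be normalized to have integral Fourier coefficients. We identify it with the graded ring $\mathcal R=\CC[X_4,X_6,X_{10},X_{12}]$. The map $\mathbf f$ embeds $\Sp_4(\ZZ)\backslash\HH_2$ in $\Proj\mathcal R$ (Igusa \cite{Igusa62}, \cite{Igusa79}).
\item[(H3)] There is a modular form of even weight $O(\Delta^{3/2})$ whose zero set is the union of the $\Sp_4(\ZZ)$-translates of the $\mathcal H_{\Delta'}$ with $\Delta/\Delta'$ the square of an integer (van der Geer \cite[Chapter IX, Section 2]{vdG}).
\end{itemize}

\begin{proposition}\label{height}
For each $\Delta$, there is a weighted homogeneous $P_\Delta\in\ZZ[X_4,X_6,X_{10},X_{12}]$ with the following properties.

(i) The form $P_\Delta(\mathbf f)$ vanishes on $\mathcal H_\Delta$, and it does not vanish at the period matrix of a typical surface.

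(ii) The weight of $P_\Delta$ is $O(\Delta^{3/2})$, and its coefficients are at most $\exp(O(\Delta^{3/2}\log2\Delta))$ in absolute value.
\end{proposition}

\begin{proof}
Since $\mathcal H_\Delta$ is connected, some irreducible factor $P\in\mathcal R$ of the form in (H3) vanishes on it. Then $P$ satisfies (i), and its weight is $w\ll\Delta^{3/2}$. It remains to find a multiple of $P$ by a non-zero scalar that has small integral coefficients. We do this in three steps.

\emph{Step 1: curves on the Humbert surface.} For an integer $s\geq2$, set
$$M_s=\begin{pmatrix}s&1\\1&ks+l\end{pmatrix},\qquad N_s=\det M_s=s(ks+l)-1.$$
Then $M_s\geq\frac13I$, and $\tau M_s\in\mathcal H_\Delta$ for every $\tau$ in the upper half-plane. For $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(N_s)$, the matrix $\left(\begin{smallmatrix}aI&bM_s\\cM_s^{-1}&dI\end{smallmatrix}\right)$ lies in $\Sp_4(\ZZ)$. Hence, if $f$ is a Siegel modular form of weight $j$, then $f(\tau M_s)$ is a modular form of weight $2j$ on $\Gamma_0(N_s)$ (see \cite{PY}). So $\tau\mapsto\mathbf f(\tau M_s)$ defines a morphism $Y_0(N_s)\to\Proj\mathcal R$. It is non-constant by (H2), because each $\Sp_4(\ZZ)$-orbit is countable. Its image contains all but finitely many points of an irreducible curve $\Gamma_s$.

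We claim that these curves are distinct. If $\tau$ is transcendental, then the solutions in (H1) for $Z=\tau M_s$ are given by $d=e=0$ and $b=-as-c(ks+l)$. They form a lattice of rank two, with the quadratic form
$$(as+c(ks+l))^2-4ac.$$
The discriminant of this binary form is $-16N_s$. If $\Gamma_s=\Gamma_{s'}$, then, since only countably many $\tau$ are algebraic, there are transcendental $\tau$ and $\tau'$ for which $\tau M_s$ and $\tau'M_{s'}$ define isomorphic polarized surfaces. Therefore $N_s=N_{s'}$, and so $s=s'$.

\emph{Step 2: linear equations for the multiples of $P$.} Let $\mathcal R_j$ be the part of $\mathcal R$ of weight $j$. For $Q\in\mathcal R_j$ with $j\leq2w$, we have
\begin{equation}\label{criterion}
P\mid Q\iff Q(\mathbf f(\tau M_s))=0\text{ identically in }\tau,\text{ for all }2\leq s\leq2w^2+2.
\end{equation}
One implication is clear. For the other, suppose that $P\nmid Q$. By B\'ezout's theorem, the set $P=Q=0$ in $\CC^4$ has dimension two and at most $2w^2$ irreducible components. So it cannot contain the cones over $2w^2+1$ distinct curves $\Gamma_s$.

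The index of $\Gamma_0(N_s)$ in $\mathrm{SL}_2(\ZZ)$ is at most $N_s^2$. By the valence formula, the right side of \eqref{criterion} holds if and only if, for each such $s$, the Fourier coefficients of index $n\leq wN_s^2$ vanish. These are linear equations in the coefficients of $Q$, and they have integral coefficients. Taking $j=w$, we see that the line $\CC P$ is defined over $\QQ$. We scale $P$ so that its coefficients are coprime integers.

\emph{Step 3: Siegel's lemma.} The Fourier coefficient of each $f_i$ at a half-integral matrix $T\geq0$ is bounded by a fixed power of $2+\tr T$. Also, $\tr(TM_s)=n$ implies $\tr T\leq3n$. So the $n$-th coefficient of $f_i(\tau M_s)$ is at most $(n+2)^{O(1)}$, and that of a monomial of weight $2w$ is at most $(n+2)^{O(w)}$. In our equations $n\leq(2\Delta)^{O(1)}$. Hence their coefficients are bounded by some $B$ with $\log B\ll w\log2\Delta$.

For $j=2w$, there are $m=\dim\mathcal R_{2w}$ unknowns. By \eqref{criterion}, the solution space has dimension $m'=\dim\mathcal R_w$. Since $\dim\mathcal R_j\asymp j^3$ for even $j\geq4$, we have $m\ll m'$. Apply Siegel's lemma \cite[Lemma 2.9.1]{BG} to $m-m'$ independent equations. It gives a non-zero integral solution $Q$ whose coefficients are at most
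$$(mB)^{(m-m')/m'}=\exp(O(w\log2\Delta)).$$
By \eqref{criterion} and Gauss's lemma, $P$ divides $Q$ over $\ZZ$. By Gelfond's inequality \cite[Lemma 1.6.11]{BG}, the largest coefficient of $P$ is at most $e^{O(w)}$ times that of $Q$. We take $P_\Delta=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{humbert-count}]
Over some number field $K$, there is an isogeny $\psi$ from $A$ to a principally polarized surface $A'$, such that the polarization of $A'$ pulls back to that of $A$. Let $m=\deg\psi$. By the $q$-expansion principle \cite[Chapter V]{FC}, the forms $f_i$ are sections of powers of the Hodge line bundle on the moduli stack over $\ZZ$. Choose a non-zero $\omega\in H^0(A',\Omega^2)$ such that the four values $f_i(A',\omega)\in K$ are algebraic integers. Set
$$\alpha_\Delta=P_\Delta(\mathbf f(A',\omega)).$$
Since $A'$ is typical, Proposition \ref{height} shows that $N_{K/\QQ}(\alpha_\Delta)$ is a non-zero integer, and that the logarithm of its absolute value is $O(\Delta^{3/2}\log2\Delta)$.

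Let $p$ and $\beta$ be as in the theorem, and let $\mathfrak p$ be a prime of $K$ above $p$. After discarding finitely many $p$, we may assume that $\omega$ generates the Hodge line of $A'$ at $\mathfrak p$. The reduction $A'_{\mathfrak p}$ is ordinary, and $m\psi\beta\psi^{-1}$ is a symmetric endomorphism of it, with discriminant in $(0,m^2Y]$. The Serre--Tate canonical lift $\widetilde A$ of $A'_{\mathfrak p}$ carries both the polarization and this endomorphism \cite[Chapter V, Section 3]{Messing}. Embed its ring of definition in $\CC$. By (H1), the surface $\widetilde A$ has a period matrix in $\mathcal H_\Delta$ for some $\Delta\leq m^2Y$. Thus $P_\Delta(\mathbf f)$ vanishes at $\widetilde A$, and hence at its special fibre $A'_{\mathfrak p}$. This means that $\mathfrak p\mid\alpha_\Delta$.

Therefore $p$ divides $\prod_{\Delta\leq m^2Y}N_{K/\QQ}(\alpha_\Delta)$. This non-zero integer has $O(Y^{5/2}\log Y)$ prime factors.
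\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{scalar}
Let $A$ be a typical surface, and let $0<\epsilon<1/10$. All but $o(\pi(x))$ primes $p\leq x$ have the following property: if $p\nmid m$ and $\theta_p$ acts on $A_p[m]$ as an integer, then $m\leq x^{3/10+\epsilon}$.
\end{corollary}

\begin{proof}
By Lemma \ref{negligible}(iii), we may assume that $A_p$ is ordinary and that $\disc\theta_p>0$. If $\theta_p-a$ kills $A_p[m]$, then $\beta=(\theta_p-a)/m$ is a symmetric endomorphism of $A_p$. If $m>x^{3/10+\epsilon}$, then
$$0<\disc\beta\leq16p/m^2\leq16x^{2/5-2\epsilon}.$$
By Theorem \ref{humbert-count}, this happens for $O(x^{1-5\epsilon}\log x)$ primes.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec:proof1}

In this section, $A$ is an abelian surface and GRH is assumed. Set
$$\pi_\ell(x)=\#\{p\leq x;\ r_\ell(p)\geq3\}.$$
For large $\ell$, it follows from \eqref{multiplier} that every $\sigma\in B(\ell)$ is the identity or a symplectic transvection $w\mapsto w+a\langle w,v\rangle v$. In both cases $\sigma+\sigma^{-1}=2$. Hence
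\begin{equation}\label{transvection}
r_\ell(p)\geq3\ \Longrightarrow\ \ell\mid p-1,\quad\theta_p=2\text{ on }A_p[\ell],\quad\text{and}\quad\ell\mid s_p-4.
\end{equation}

\begin{lemma}\label{small}
For large $\ell\leq x$, we have
$$\pi_\ell(x)\ll\frac{\li(x)}{\ell\log\ell}+\ell\sqrt x\log x.$$
If $A$ is not typical, then the second term can be replaced by $\sqrt x\log x$.
\end{lemma}

\begin{proof}
By Lemmas \ref{grh}(i) and \ref{b}, the primes with $F_p=1$ in $G(\ell)$ number
\begin{equation}\label{identity}
\frac{\li(x)}{\#G(\ell)}+O(\sqrt x\log x)\ll\frac{\li(x)}{\ell\log\ell}+\sqrt x\log x.
\end{equation}
Let $X$ be the product of $A[\ell]$ with the set of primitive $\ell$-th roots of unity. Then $\#X^\sigma$ equals $(\ell-1)\ell^{d_\ell(\sigma)}$ if $\sigma\in S(\ell)$, and it is $0$ otherwise. We apply Lemma \ref{grh}(ii), and we use the asymptotic formula in \eqref{identity} to remove the identity from both sides. This gives
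\begin{align*}
(\ell-1)\ell^3\,\#\{p\leq x;\ r_\ell(p)=3\}&\leq\frac{\li(x)}{\#G(\ell)}\sum_{\sigma\neq1}\#X^\sigma+O(\ell^5\sqrt x\log x)\\
&\leq\bigl(\ell^2+(\ell-1)\ell^3b_\ell\bigr)\li(x)+O(\ell^5\sqrt x\log x).
\end{align*}
The first assertion now follows from Lemma \ref{b}.

Suppose that $A$ is not typical. Then $A_{\Qbar}$ is non-simple, or has real, quaternionic, or quartic complex multiplication. In each case it has a symmetric endomorphism $\varphi$ with $\disc\varphi>0$. Let $L/\QQ$ be a Galois extension of degree $n$ over which $\varphi$ is defined, and let $G'\subset G(\ell)$ be the image of $\Gal(\Qbar/L)$. This is a normal subgroup of index at most $n$, and it commutes with $\varphi$.

If $B(\ell)=\{1\}$, then \eqref{identity} suffices. Otherwise, let $T\in B(\ell)$ be a transvection, with centre $v$. Since $T$ has order $\ell>n$, it lies in $G'$, and so $v$ is an eigenvector of $\varphi$. As $\ell\nmid\disc\varphi$, the space $A[\ell]$ is the orthogonal sum of two eigenplanes $W_1$ and $W_2$ of $\varphi$, which do not depend on $T$. One of them contains $v$, and $T$ fixes the other pointwise. Thus $B(\ell)\subset J_1\cup J_2$, where $J_i$ is the pointwise stabilizer of $W_i$ in $G(\ell)$.

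Let $J=J_i$ and $X=G(\ell)/J$. The plane $W_i$ is non-degenerate, so $J\subset S(\ell)$. By Lemma \ref{u}, the elements $u^j$ with $0\leq j\leq\kappa\log\ell$ lie in distinct cosets of $J$ in $S(\ell)$. Hence $\#X\gg\ell\log\ell$. Moreover, $G'$ normalizes $J$, so every element conjugate to an element of $J$ fixes at least $\#X/n$ points of $X$. By Lemma \ref{grh}(ii), the number of $p\leq x$ with such a Frobenius element is $O(\li(x)/\#X+\sqrt x\log x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (iii) is Proposition \ref{positivity}. For every $y$, the primes $p>y$ with $r(p)\leq2$ lie in $\mathcal C_y(2)$. So their upper density is at most $c_A(2)$. For the lower bounds, fix a small $\epsilon>0$ and a large $y$. Since $r_p(p)\leq2$, we must remove from $\mathcal C_y(2)$ the primes with $r_\ell(p)\geq3$ for some $\ell>y$, $\ell\neq p$.

\emph{Case (i).} By Lemma \ref{small},
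$$\sum_{y<\ell\leq x^{1/2-\epsilon}}\pi_\ell(x)\ll\frac{\li(x)}{\log y}+x^{1-\epsilon}\log x.$$
By \eqref{transvection} and the Brun--Titchmarsh inequality, the primes $\ell$ with $x^{1/2-\epsilon}<\ell\leq8\sqrt x$ remove $O(\epsilon\li(x))$ primes $p$ once $x$ is large. If $r_\ell(p)\geq3$ with $\ell>8\sqrt x$, then $s_p=4$ by \eqref{weil} and \eqref{transvection}. By Lemma \ref{negligible}(i), there are $o(\li(x))$ such primes. Hence
$$\liminf_{x\to\infty}\frac{N_A(x)}{\li(x)}\geq\delta_y(2)-O\left(\frac1{\log y}+\epsilon\right).$$
Letting $y\to\infty$ and $\epsilon\to0$ proves (i).

\emph{Case (ii).} By Lemma \ref{small},
$$\sum_{y<\ell\leq x^{1/4-\epsilon}}\pi_\ell(x)\ll\frac{\li(x)}{\log y}+x^{1-2\epsilon}\log x.$$
By \eqref{transvection} and Corollary \ref{scalar}, the primes $\ell>x^{3/10+\epsilon}$ remove $o(\li(x))$ primes $p$ in total. In the remaining range, we use only that $\ell\mid p-1$. By Lemma \ref{grh}(iii) and Mertens' theorem,
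$$\sum_{x^{1/4-\epsilon}<\ell\leq x^{3/10+\epsilon}}\#\{p\leq x;\ p\in\mathcal C_y(2),\ \ell\mid p-1\}=\left(\delta_y(2)\log\frac{3/10+\epsilon}{1/4-\epsilon}+o(1)\right)\li(x).$$
Therefore
$$\liminf_{x\to\infty}\frac{N_A(x)}{\li(x)}\geq\delta_y(2)\left(1-\log\frac{3/10+\epsilon}{1/4-\epsilon}\right)-O\left(\frac1{\log y}\right).$$
Letting $y\to\infty$ and $\epsilon\to0$ proves (ii).
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:proof2}

In this section, $A$ is a typical surface. There are two ways in which the $\ell$-part of $A(\FF_p)$ can fail to be cyclic, according to whether $\ell$ divides $p-1$.

\begin{lemma}\label{two-types}
Suppose that $r_\ell(p)\geq2$.

(i) Let $\ell$ be large, with $\ell\nmid p(p-1)$, and let $\ell^a\,\Vert\,i(p)$. Then $a\geq1$, and $\theta_p=p+1$ on $A_p[\ell^a]$.

(ii) If $\ell\mid p-1$ and $\ell>4p^{3/4}$, then $|s_p|\leq8$.

(iii) If $\ell=p$ and $p$ is large, then $|s_p|\leq8$.
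\end{lemma}

\begin{proof}
(i) By \eqref{multiplier}, we have $r_\ell(p)=2$. So the $\ell$-part of $A(\FF_p)$ is $\ZZ/\ell^a\times\ZZ/\ell^b$ with $1\leq a\leq b$. On $A_p[\ell^a]$, the kernel of $F-1$ is thus isomorphic to $(\ZZ/\ell^a)^2$. By the Smith normal form, so is its cokernel. By duality, so is the kernel of the adjoint $V-1$, which is the kernel of $F-p$. The two kernels meet trivially, because $p-1$ is prime to $\ell$. Hence their sum is $A_p[\ell^a]$. On each of them, $F+V=p+1$.

(ii) Both $\#A(\FF_p)$ and $(p-1)^2$ are divisible by $\ell^2$. By \eqref{weil}, their difference is $4p+t_p-s_p(p+1)$, which has absolute value at most $16p^{3/2}<\ell^2$. So the difference is zero, and $|s_p|(p+1)\leq8p$.

(iii) Here $p^2$ divides $\#A(\FF_p)$, and $\#A(\FF_p)<2p^2$. So $\#A(\FF_p)=p^2$, and \eqref{weil} gives $s_p(p+1)=2p+1+t_p$. Hence $|s_p|\leq6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(i) and (ii)]
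Fix $0<\eta<\min\{\epsilon/2,1/100\}$ and a large $y$. Let $\mathcal G(x)$ be the set of primes $p$ in $(x/\log x,x]$ with
$$P_1(p-1)>x^{3/4+\eta}\qquad\text{and}\qquad P_2(p-1)\leq x^{1/6-\eta}.$$
Under the Poisson--Dirichlet law, the largest part has density $1/t$ on $(1/2,1)$. Given that it equals $t$, the remaining parts form an independent copy of the law scaled by $1-t$. The largest part of that copy, before scaling, is at most $1/v$ with probability $\rho(v)$. Hence, by Theorem \ref{PD}, we have $\#\mathcal G(x)\sim\gamma_\eta\li(x)$, where, as $\eta\to0$,
\begin{equation}\label{gamma}
\gamma_\eta\to\int_{3/4}^1\rho(6-6t)\frac{dt}t=\log\frac65+\int_1^{3/2}\frac{1-\log v}{6-v}\,dv\geq\log\frac65+\frac15\left(1-\frac32\log\frac32\right)>0.2606.
\end{equation}
We choose $\eta$ so small that $\gamma_\eta>0.2605$.

We first bound the contribution to $i(p)$ of the primes $\ell>y$. Let $X=A[\ell]\setminus\{0\}$. By (S3), the group $G(\ell)$ is transitive on $X$. If $\ell\neq p$ and $r_\ell(p)\geq2$, then $F_p$ fixes at least $\ell^2-1$ points of $X$. So Lemma \ref{grh}(ii) gives
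$$\sum_{y<\ell\leq x^{1/6-\eta}}\#\{p\leq x;\ r_\ell(p)\geq2\}\ll\sum_{y<\ell\leq x^{1/6-\eta}}\left(\frac{\li(x)}{\ell^2}+\ell^2\sqrt x\log x\right)\ll\frac{\li(x)}y+x^{1-3\eta}\log x.$$
We remove these primes from $\mathcal G(x)$. We also remove the primes with $|s_p|\leq8$, and those that fail the conclusion of Corollary \ref{scalar} with $\eta$ in place of $\epsilon$. By Lemma \ref{negligible}(iii) and that corollary, the resulting set $\mathcal G'(x)$ satisfies
\begin{equation}\label{removed}
\#\mathcal G(x)-\#\mathcal G'(x)\leq\bigl(O(1/y)+o(1)\bigr)\li(x).
\end{equation}

Let $p\in\mathcal G'(x)$, and write $i(p)=nm$, where $n$ is composed of primes $\ell\leq y$ and $m$ of primes $\ell>y$. Every prime $\ell\mid m$ has $r_\ell(p)\geq2$, so $\ell>x^{1/6-\eta}$. By Lemma \ref{two-types}(iii), we have $\ell\neq p$. If $\ell\mid p-1$, then $\ell=P_1(p-1)>x^{3/4+\eta}$, which contradicts Lemma \ref{two-types}(ii) once $x$ is large. Therefore Lemma \ref{two-types}(i) applies to every $\ell\mid m$, and $\theta_p=p+1$ on $A_p[m]$. By Corollary \ref{scalar},
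$$m\leq x^{3/10+\eta}<\bigl(x^{1/6-\eta}\bigr)^2.$$
Hence $m$ is $1$ or a prime, and $m\leq p^{3/10+\epsilon}$ once $x$ is large.

To prove (i), take $y$ so large that the term $O(1/y)$ in \eqref{removed} is below $10^{-4}$. Since $n$ divides $\#A(\FF_p)$, Lemma \ref{negligible}(ii) gives an $N$ such that $n\leq N$ outside a set of upper density $10^{-4}$. Then $\mathcal P_N$ has lower density at least $0.26$.

To prove (ii), note that $n=1$ if $p\in\mathcal C_y(1)$. Set
$$Z(p)=\sum_{\substack{q\mid p-1\\ x^{1/6-\eta}<q\leq x^{1/2-\eta}}}\frac{\log q}{\log x}.$$
We have $Z(p)\leq1$ for all $p\leq x$, and $Z(p)=0$ on $\mathcal G(x)$. By Lemma \ref{grh}(iii) and Mertens' theorem,
$$\#\bigl(\mathcal G(x)\setminus\mathcal C_y(1)\bigr)\leq\sum_{\substack{p\leq x\\ p\notin\mathcal C_y(1)}}(1-Z(p))=\left(\frac23(1-\delta_y(1))+o(1)\right)\li(x).$$
Since $\delta_y(1)\geq c_A(1)$, part (ii) follows from this and \eqref{removed}.
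\end{proof}

\section{Proof of Theorem \ref{main3}}\label{sec:proof3}

\begin{proof}[Proof of Theorem \ref{main3}]
Set $v=8g^2+4$. By Theorem \ref{PD}, there are $(\rho(v)+o(1))\li(x)$ primes $p\leq x$ with $P_1(p-1)\leq x^{1/v}$. For these primes, \eqref{multiplier} shows that $r_\ell(p)\leq g$ for every $\ell>x^{1/v}$. Since $\#G(\ell)\leq\ell^{4g^2}$, Lemmas \ref{b} and \ref{grh}(i) give
$$\sum_{y<\ell\leq x^{1/v}}\#\{p\leq x;\ r_\ell(p)>g\}\ll\frac{\li(x)}{\log y}+x^{1/2+(4g^2+1)/v}\log x.$$
The exponent of $x$ in the last term is less than $1$. Fix $y$ so large that this sum is at most $\frac13\rho(v)\li(x)$ for large $x$. Then take $N$ from Lemma \ref{negligible}(ii), with $\eta=\frac13\rho(v)$.

There remain at least $(\frac13\rho(v)+o(1))\li(x)$ primes $p\leq x$. For each of them, the product of the Sylow $\ell$-subgroups of $A(\FF_p)$ with $\ell>y$ is generated by $g$ elements, and it has index at most $N$.
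\end{proof}

\section{Surfaces with maximal image}\label{sec:maximal}

It remains to bound the constant $c_A(1)$. The following bound holds whatever the entanglement between the division fields.

\begin{proposition}\label{maximal}
If the surface $A$ has maximal image, then $c_A(1)>0.79$.
\end{proposition}

\begin{proof}
Let $e_\ell$ be the proportion of $\sigma\in\GSp_4(\FF_\ell)$ with $d_\ell(\sigma)\geq2$. By \eqref{constant}, we have $c_A(1)\geq1-\sum_\ell e_\ell$.

Under the isomorphism $\Sp_4(\FF_2)\cong S_6$, the non-zero vectors correspond to the two-element subsets of a set of six letters. A permutation fixes at least three of these subsets if and only if its cycle type is $1^6$, $2\,1^4$, $2^21^2$, $2^3$, or $3\,1^3$. Thus
$$e_2=\frac{1+15+45+15+40}{720}=\frac{116}{720}.$$
For odd $\ell$, Witt's theorem shows that $\GSp_4(\FF_\ell)$ has two orbits on ordered pairs of independent vectors, according to whether their pairing vanishes. An element with $d_\ell\geq2$ fixes at least $\#\GL_2(\FF_\ell)$ such pairs. By Burnside's lemma, $e_\ell\leq2/\#\GL_2(\FF_\ell)$. Since $\#\GL_2(\FF_\ell)\geq\frac9{10}\ell^4$ for $\ell\geq11$, we get
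$$\sum_\ell e_\ell\leq\frac{116}{720}+\frac1{24}+\frac1{240}+\frac1{1008}+\frac{20}9\sum_{n\geq11}\frac1{n^4}<0.21.$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(iii)]
By part (ii) and Proposition \ref{maximal}, the lower density of $\mathcal P_1$ is at least $0.26-\frac23\cdot0.21=0.12$.
\end{proof}

\end{document}
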